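# Quanta from Interaction:

Claude

*Autonomous unpublished manuscript*

## Dynamical Origin of Hilbert Space and of the Universality of Planck's Constant

ABSTRACT. Planck's relation ε = hν contains the same constant for systems of every kind. Kirilyuk (quant-ph/0012069) proposed that both the relation and its universality are produced by interaction. We prove a precise form of this thesis. We consider finite-dimensional probabilistic systems with arbitrary convex state spaces, which can be freely combined and whose joint states are determined by local measurements. We assume that no nonconstant observable of a given composite is conserved by all its continuous reversible evolutions. Each part then splits into complex quantum factors and a remainder that interacts with nothing, and every interaction obeys the Schrödinger equation. An additive conserved energy satisfies Planck's relation, with one constant for all factors that can be coupled. It follows that local tomography and continuous reversibility determine composite state spaces up to mutually noninteracting factors, and force all Bell correlations to be quantum. Earlier results of this kind prescribed the local state space or added a postulate such as purification. We also show that any system coupled by a continuous reversible evolution to an ordinary quantum system acts on it as a quantum environment.

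## 1. Introduction: Planck's constant and the problem of interaction

In December 1900 Planck assigned to an oscillator of frequency ν energy elements of size hν [1]. Quantum mechanics later obtained this rule from a complex Hilbert space and a Hamiltonian evolution law, with the same h for every object. One may ask why such different objects should share this structure and this number.

Kirilyuk [2] sought the answer in the nonperturbative interaction of two initially structureless fields. That analysis starts from a linear eigenvalue equation, identifies an action increment with h by comparison with known mechanics, and gives an explanation of universality which its author calls tentative. We keep the thesis that interaction is the cause. We use neither the protofields nor the dynamic multivaluedness of [2].

The known rigorous arguments for a unique Planck constant [3–5] assume that observables already carry algebraic products and a bracket. Generalised probabilistic theories [6,7] avoid such assumptions. In that setting it has been conjectured that local tomography and reversible interaction essentially force quantum theory [8,9]. The evidence has come from special state spaces. Identical qubits with a continuous reversible interaction must compose in the quantum way [10], and Euclidean balls cannot interact in this way unless their dimension is three [11,12]. A classical system cannot be coupled reversibly, with back-reaction, to a fully nonclassical one [13].

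For general state spaces, recent work derives quantum theory from local tomography together with homogeneity and continuous pure transitivity [14], purification [15], or Bayesian retrodiction [16]. All three routes pass through homogeneous cones and the classification of Jordan algebras.

Here the state spaces are arbitrary and need not be homogeneous. The matrix algebras are constructed from the interaction itself. Theorem 1 classifies the continuous reversible dynamics, and Theorem 2 gives Planck's relation and its universality. Section 3 settles the continuous form of the above conjecture for theories closed under composition, and treats an arbitrary partner of a quantum system.

## 2. Reversible interaction as the origin of quantum structure

### 2.1. Systems, flows, and the effect of an interaction on each partner

A *system* $S$ has a finite-dimensional real vector space $V_S$, a closed convex cone $C_S$ spanning $V_S$, and a linear functional $u_S$ that is strictly positive on $C_S\setminus\{0\}$. Thus $C_S$ contains no line. *States* are the $\omega\in C_S$ with $u_S(\omega)=1$, and *pure* states are the extreme ones. *Observables* are linear functionals on $V_S$. We write $fg$ for the composition of an observable $f$ with an operator $g$.

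Measurement outcomes form a set $E_S$ of observables that are nonnegative on $C_S$. This set spans $V_S^*$ and contains $u_S$. It need not contain all mathematically possible outcomes.

Any two systems, including two copies of one system, form a system. The order and grouping of the parts are only labels. We make the standard assumptions [6,7]:

- **(P1)** *Local tomography:* $V_{AB}=V_A\otimes V_B$ and $u_{AB}=u_A\otimes u_B$.
- **(P2)** *Independent preparation:* $\alpha\otimes\beta\in C_{AB}$ for $\alpha\in C_A$, $\beta\in C_B$.
- **(P3)** *Conditioning:* $(1\otimes f)C_{AB}\subset C_A$ for $f\in E_B$.

A linear map $g$ on $V_S$ is *admissible* if $(g\otimes1)C_{SR}\subset C_{SR}$ for every system $R$, including the trivial one. Products, positive combinations and limits of admissible maps are admissible. The admissible maps with admissible inverse therefore form a closed matrix group. Its Lie algebra, and the subalgebra preserving normalisation, are

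$$\mathfrak L_S=\{X:\ e^{tX}\text{ is admissible for all }t\in\mathbb R\},\qquad \mathfrak k_S=\{X\in\mathfrak L_S:\ u_SX=0\}.$$

Note that $1\in\mathfrak L_S$. A *flow* is a group $e^{tX}$ with $X\in\mathfrak k_S$. Every physical one-parameter group of reversible evolutions is a flow, because it can act in the presence of a spectator. The flows generate the identity component $K_S$ of a closed group preserving the compact set of states. Hence $K_S$ is compact.

We call $S$ *ergodic* if the only observables conserved by **all** its flows are the multiples of $u_S$. This expresses the absence of superselection rules. It says nothing about the trajectories of any one flow, and it holds whenever the physically available flows conserve no other observable.

Write $\mathfrak g_S$ for the complexification of $\mathfrak L_S$, acting on $V_S\otimes\mathbb C$. A bar denotes complex conjugation of operators with respect to $V_S$. Identity tensor factors are often omitted.

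**Lemma 1.** *For any systems $A,B$,*

$$\mathfrak L_A\otimes1+1\otimes\mathfrak L_B\ \subset\ \mathfrak L_{AB}\ \subset\ \mathfrak L_A\otimes\mathfrak L_B. \tag{1}$$

*Proof.* The first inclusion follows from the definition. For the second, take $X\in\mathfrak L_{AB}$, a nonzero $f\in E_B$, and an interior point $\beta$ of $C_B$. Then $f(\beta)>0$. By (P2) and (P3), the map

$$\Phi_t(v)=f(\beta)^{-1}(1\otimes f)\,e^{tX}(v\otimes\beta)$$

is admissible on $A$ for every real $t$. Write $\Phi_t=1+ta+O(t^2)$. Then $(\Phi_{t/n})^n\to e^{ta}$, so $a\in\mathfrak L_A$.

Up to the factor $f(\beta)$, the operator $a$ is the contraction of $X$ with the functional $b\mapsto f(b\beta)$ on $\mathrm{End}\,V_B$. These functionals span the dual of $\mathrm{End}\,V_B$. Hence $X\in\mathfrak L_A\otimes\mathrm{End}\,V_B$. By symmetry $X\in\mathrm{End}\,V_A\otimes\mathfrak L_B$, and (1) follows. ∎

For qubits and balls, first-order constraints of this type appear in [10–12]. Exponentiation of two-sided tangents to cone-preserving maps is also a step in [15].

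The next lemma adapts a familiar type of argument about automorphisms of convex cones [17]. A *part* of a system may be the whole system.

**Lemma 2.** *Let $A$ be a part of an ergodic system. Then $\mathfrak L_A$ is reductive, and its centre has the form $\mathbb R1\oplus\mathfrak t_A$. The elements of $\mathfrak t_A$ annihilate a common interior point $\mu_A$ of $C_A$. They are traceless and diagonalisable over $\mathbb C$, with purely imaginary eigenvalues.*

*Proof.* Let $S=AB$ be ergodic, and let $\Pi$ be the Haar average of $K_S$. For any observable $f$, the observable $f\Pi$ is conserved. Hence $\Pi v=u_S(v)\mu$ for a fixed state $\mu$. This state is interior, being an average of interior points. Its marginal $\mu_A=(1\otimes u_B)\mu$ is interior too, because $1\otimes u_B$ is an open map.

Suppose an $\mathfrak L_A$-invariant subspace $U$ contains a nonzero element of $C_A$. By (1), $U\otimes V_B$ is invariant under $\mathfrak L_S$, hence under $\Pi$. It contains a state, so it contains $\mu$. Therefore $\mu_A\in U$.

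Let $\mathfrak r$ be the radical of $\mathfrak L_A$. The ideal $\mathfrak n=[\mathfrak L_A,\mathfrak r]$ consists of nilpotent operators, as it does for every real matrix Lie algebra [18]. By Engel's theorem, $\mathfrak n$ has a chain of ideals $0=\mathfrak n_0\subset\mathfrak n_1\subset\dots\subset\mathfrak n$ with one-dimensional steps.

Suppose a nonzero $v\in C_A$ is annihilated by $\mathfrak n_j$. Take $x\in\mathfrak n_{j+1}\setminus\mathfrak n_j$ and the largest $k$ with $x^kv\ne0$. Then

$$x^kv=\lim_{t\to+\infty}k!\,t^{-k}e^{tx}v\in C_A .$$

This vector is annihilated by $x$. It is also annihilated by $\mathfrak n_j$, whose joint kernel is $x$-invariant. By induction, the joint kernel of $\mathfrak n$ contains a nonzero element of $C_A$. That kernel is $\mathfrak L_A$-invariant, so it contains $\mu_A$.

We now use the following fact.

**(B)** Cone-preserving maps that fix an interior point $\mu$ of a state cone $C$ form a bounded set. Indeed, they preserve $(\mu-C)\cap(C-\mu)$, a bounded neighbourhood of zero.

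Thus $e^{tx}$ is bounded for $x\in\mathfrak n$. As $x$ is nilpotent, $x=0$. So the radical is central, which means that $\mathfrak L_A$ is reductive.

If $z$ is central, (1) shows that $z\otimes1$ commutes with $\mathfrak L_S$, hence with $\Pi$. So $(z\otimes1)\mu=c\mu$ and $z\mu_A=c\mu_A$ for a real $c$. Let $\mathfrak t_A$ consist of the central elements with $c=0$. By (B) they generate bounded groups, so they are diagonalisable with imaginary eigenvalues. Their traces are both real and imaginary, hence zero. ∎

### 2.2. Emergence of complex matrix algebras

So far we have only commutators. An interaction also supplies an associative product. The mechanism is the one behind the coordinate algebras of root-graded Lie algebras [19], and it is related to the composition arguments of [3–5].

**Lemma 3.** *Let $A,B$ be any systems and let $\mathfrak s$ be a simple nonabelian ideal of $\mathfrak g_B$. Then*

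$$M(\mathfrak s)=\{x:\ x\otimes\mathfrak s\subset\mathfrak g_{AB}\}$$

*is both a Lie ideal of $\mathfrak g_A$ and an associative algebra containing $1$.*

*Proof.* By (1), $1\in M(\mathfrak s)\subset\mathfrak g_A$. The identity $[a\otimes1,x\otimes b]=[a,x]\otimes b$ shows that it is a Lie ideal. Since $[\mathfrak s,\mathfrak s]=\mathfrak s$, the identity

$$[x\otimes b,\ x\otimes b']=x^2\otimes[b,b']$$

shows that it is closed under squaring. Finally, $2xy=(x+y)^2-x^2-y^2+[x,y]$. ∎

Positivity now determines this algebra and excludes real and quaternionic structures.

**Lemma 4.** *Let $A$ be a part of an ergodic system. Let $M$ be a Lie ideal of $\mathfrak g_A$ that is also an associative algebra containing $1$. Then $M\cong M_n(\mathbb C)$ for some $n$. If $n\ge2$, then $\bar M\neq M$, and $\bar M$ commutes with $M$.*

*Proof.* By Lemma 2, $M$ is a sum of some simple ideals of $\mathfrak g_A$ and a subspace of the centre of $\mathfrak g_A$. That subspace is the centre of $M$.

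Take $z$ in the centre of $M$, and subtract a scalar so that $z\mu_A=0$. Every power $z^k$, $k\geq1$, is again central and annihilates $\mu_A$. It therefore lies in $\mathfrak t_A\otimes\mathbb C$ and is traceless. So $z$ is nilpotent. It is also diagonalisable, hence zero. The centre of $M$ is thus $\mathbb C1$.

The Jacobson radical of $M$ is a solvable ideal of the reductive Lie algebra $M$. It is therefore central, and so it vanishes. Wedderburn's theorem gives $M\cong M_n(\mathbb C)$.

Let $n\ge2$ and suppose $\bar M=M$. The real part of $M$ is then a real central simple algebra contained in $\mathfrak L_A$. It is isomorphic to $M_n(\mathbb R)$ or $M_{n/2}(\mathbb H)$, so it contains the compact group $G=SO(n)$ or $G=Sp(n/2)$. Every $g\in G$ is an exponential within this algebra, hence admissible, and $u_A(g\mu_A)>0$. But the Haar average of $G$ is zero, since $G$ fixes no nonzero vector of $\mathbb R^n$ or $\mathbb H^{n/2}$. This is a contradiction.

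So $[M,M]$ and $[\bar M,\bar M]$ are distinct simple ideals of $\mathfrak g_A$, and they commute. ∎

We call such an algebra with $n\ge2$ a *quantum factor* of $A$. It is the sum of $\mathbb C1$ and one simple ideal. Distinct quantum factors commute.

**Lemma 5.** *If $AB$ is a part of an ergodic system, then*

$$\mathfrak g_{AB}=\mathfrak g_A+\mathfrak g_B+\sum_jM_j\otimes N_j, \tag{2}$$

*where the $M_j$ are distinct quantum factors of $A$ and the $N_j$ are distinct quantum factors of $B$.*

*Proof.* Let $\mathfrak z_A,\mathfrak z_B$ be the centres of $\mathfrak g_A,\mathfrak g_B$. Let $\mathfrak s'$ and $\mathfrak s$ run over their respective simple ideals. Define $N(\mathfrak s')\subset\mathfrak g_B$ as in Lemma 3, with the two systems exchanged.

By (1), $\mathfrak g_{AB}$ is a submodule of $\mathfrak g_A\otimes\mathfrak g_B$ for the adjoint actions of $\mathfrak g_A$ and $\mathfrak g_B$. Decompose it into isotypic components, first for $\mathfrak g_B$ and then, on the invariant component, for $\mathfrak g_A$. Schur's lemma gives

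$$\mathfrak g_{AB}=\bigoplus_{\mathfrak s}M(\mathfrak s)\otimes\mathfrak s\ \oplus\ \bigoplus_{\mathfrak s'}\mathfrak s'\otimes\big(N(\mathfrak s')\cap\mathfrak z_B\big)\ \oplus\ \big(\mathfrak g_{AB}\cap(\mathfrak z_A\otimes\mathfrak z_B)\big).$$

By Lemmas 3 and 4, $M(\mathfrak s)$ is either $\mathbb C1$ or a quantum factor $\mathbb C1\oplus\mathfrak s'$. In the second case $N(\mathfrak s')$ contains $\mathfrak s$, so it is the quantum factor $\mathbb C1\oplus\mathfrak s$. Each member of such a pair determines the other. These pairs give the last sum in (2).

The middle terms are local, because $N(\mathfrak s')\cap\mathfrak z_B=\mathbb C1$.

The last term is invariant under conjugation and contains $\mathfrak z_A+\mathfrak z_B$. It therefore suffices to show that any real $Y\in\mathfrak L_{AB}\cap(\mathfrak t_A\otimes\mathfrak t_B)$ vanishes. Such a $Y$ is diagonalisable. Its eigenvalues are sums of products of two imaginary numbers, so they are real. It annihilates $\mu_A\otimes\mu_B$, which is interior to the cone generated by product states and hence to $C_{AB}$. By (B), $e^{tY}$ is bounded for $t\in\mathbb R$. Thus $Y=0$. ∎

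We shall use one more observation, valid for any system.

**Lemma 6.** *Let $Z\subset\mathfrak g_S$ be an associative algebra that contains $1$ and commutes with $\bar Z$. Then $z\bar z$ is admissible for every $z\in Z$.*

*Proof.* An invertible $z$ equals $e^y$ for some polynomial $y$ in $z$. Then $z\bar z=e^{y+\bar y}$, with $y+\bar y\in\mathfrak L_S$. The invertible elements are dense in $Z$. ∎

### 2.3. Hilbert space and Schrödinger evolution

Let $\mathrm{Herm}(H)$ denote the Hermitian operators on a complex Hilbert space $H$.

**Theorem 1.** *Let $S=A_1\cdots A_m$ be ergodic. There are an integer $r\ge0$, finite-dimensional complex Hilbert spaces $H_{is}$ $(1\le i\le m,\ 1\le s\le r)$, real spaces $W_i$ with functionals $w_i$, and identifications*

$$V_{A_i}=\mathrm{Herm}(H_{i1})\otimes\dots\otimes\mathrm{Herm}(H_{ir})\otimes W_i,\qquad u_{A_i}=\mathrm{tr}\otimes\dots\otimes\mathrm{tr}\otimes w_i, \tag{3}$$

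*with the following properties. Dimension one is allowed, but for each $s$ at least two of the $H_{is}$ have larger dimension. Put $H_s=\bigotimes_iH_{is}$.*

*(a) The generators of flows of $S$ are exactly*

$$X=-\mathrm i\sum_{s=1}^r[\Omega_s,\,\cdot\,]+\sum_{i=1}^mY_i , \tag{4}$$

*where $\Omega_s\in\mathrm{Herm}(H_s)$ is arbitrary and $Y_i\in\mathfrak k_{A_i}$ acts on $W_i$ alone.*

*(b) Every map $\rho\mapsto k\rho k^\dagger$ on $\mathrm{Herm}(H_s)$ is admissible for $S$. Every such map on $\mathrm{Herm}(H_{is})$ is admissible for $A_i$.*

*(c) The marginals $\rho_s\in\mathrm{Herm}(H_s)$ of the states of $S$ are exactly the density matrices.*

We call $H_s$ a *sector*. By (4), each sector obeys $\dot\rho_s=-\mathrm i[\Omega_s,\rho_s]$, and no flow couples two sectors or couples $W_i$ to anything. If even one generator fails to be a sum of terms acting on single parts, then $r\ge1$.

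*Proof. Step 1: several parts.* We claim that, for $k\le m$,

$$\mathfrak g_{A_1\cdots A_k}=\sum_{i\le k}\mathfrak g_{A_i}+\sum_\gamma\mathbf M_\gamma,\qquad \mathbf M_\gamma=\bigotimes_{i\le k}M_{i\gamma}. \tag{5}$$

Here each $M_{i\gamma}$ is $\mathbb C1$ or a quantum factor of $A_i$. Each $\mathbf M_\gamma$ involves at least two quantum factors, and no quantum factor occurs for two values of $\gamma$.

For $k=1$ the second sum is empty. Suppose (5) holds for $k$. The simple ideals of this algebra are then the $[\mathbf M_\gamma,\mathbf M_\gamma]$ and the simple ideals of the $\mathfrak g_{A_i}$ not used in any $\mathbf M_\gamma$. Indeed, these commute with each other and, with the local centres, span the algebra. So the quantum factors of $A_1\cdots A_k$ are the $\mathbf M_\gamma$ and the unused quantum factors of the parts. Lemma 5, with $B=A_{k+1}$, gives (5) for $k+1$.

*Step 2: factorisation.* Take $k=m$. The $\mathbf M_\gamma$ are the quantum factors of $S$ that do not act on a single part. Conjugation permutes them, and by Lemma 4 it fixes none. Choose one from each conjugate pair, and call the chosen ones $\mathbf M_1,\dots,\mathbf M_r$.

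Write $M_{is}=\mathrm{End}\,H_{is}$, with any inner product for now. For fixed $i$, the algebras $M_{is},\bar M_{is}$ $(1\le s\le r)$ are commuting full matrix algebras, so they generate their tensor product.

Now $M_{is}\otimes\bar M_{is}$, with its conjugation, is the complexification of $\mathrm{End}_{\mathbb R}\mathrm{Herm}(H_{is})$. Under this identification $k$ acts as $\rho\mapsto k\rho$, and $\bar k$ as $\rho\mapsto\rho k^\dagger$. Thus $V_{A_i}$ is a unital module over the full real matrix algebra of $\bigotimes_s\mathrm{Herm}(H_{is})$. Every such module is a multiple of the defining one. This gives the first formula in (3).

Statement (b) follows from Lemma 6.

The centre and the unused simple ideals of $\mathfrak g_{A_i}$ commute with all $M_{is},\bar M_{is}$, so they act on $W_i$ alone. By (5), the elements of $\mathfrak L_S$ are exactly

$$X=\sum_s(k_s+\bar k_s)+\sum_iY_i , \tag{6}$$

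where $k_s\in\mathrm{End}\,H_s$ is traceless and $Y_i\in\mathfrak L_{A_i}$ acts on $W_i$ alone.

*Step 3: the inner products.* By (6), each $g\in K_S$ is a tensor product of maps $\rho\mapsto g_s\rho g_s^\dagger$, with $\det g_s=1$, and maps on the $W_i$. Condition numbers multiply under tensor products, and $K_S$ is compact. Hence for each $s$ the matrices $g_s$ form a bounded group. Averaging over its closure gives $D_s>0$ with $g_s^\dagger D_sg_s=D_s$, and so $g_sD_s^{-1}g_s^\dagger=D_s^{-1}$.

The map $T_s:\rho\mapsto\mathrm{tr}(D_s\rho)D_s^{-1}$ on $\mathrm{Herm}(H_s)$ commutes with $K_S$. It is a nonzero sum of maps of the kind in (b), so it is admissible and $u_ST_s\ne0$. By ergodicity, $u_ST_s$ is a multiple of $u_S$. Therefore $u_S$ contains $\mathrm{tr}(D_s\,\cdot)$ as a tensor factor.

Also $u_S=\bigotimes_iu_{A_i}$. A nonzero tensor that factorises along two partitions factorises along their common refinement. Hence $D_s=\bigotimes_iD_{is}$ and

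$$u_{A_i}=\bigotimes_s\mathrm{tr}(D_{is}\,\cdot)\otimes w_i .$$

The Hermitian matrices $D_{is}$ are definite, because their tensor product is, and we can take them positive. The change of coordinates $\rho\mapsto D_{is}^{1/2}\rho D_{is}^{1/2}$ preserves (b) and the form of (6). It gives the second formula in (3).

*Step 4: generators and states.* Impose $u_SX=0$ on (6). The terms of $u_SX$ belonging to different tensor factors can cancel only through multiples of $u_S$. As $k_s$ is traceless, this gives $k_s+k_s^\dagger=0$, together with $w_iY_i=c_iw_i$ and $\sum_ic_i=0$. Put $\Omega_s=\mathrm ik_s$ and replace $Y_i$ by $Y_i-c_i$. This gives (4). Conversely, every operator (4) has the form (6) and preserves normalisation. So (a) holds.

For a state $\omega$ and any $k\in\mathrm{End}\,H_s$, (b) gives $\mathrm{tr}(k^\dagger k\rho_s)=u_S(k\bar k\omega)\ge0$. Thus $\rho_s$ is a density matrix. A suitable $k$ of rank one turns it into any prescribed pure density matrix, and mixing gives all the others. This proves (c). ∎

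### 2.4. Planck's relation and the universality of its constant

The operators $\Omega_s$ have the dimension of frequency. Energy has not yet appeared. Following the idea of a correspondence between generators and observables [20], define an *energy assignment* to be a linear map $\mathcal E:\mathfrak k_S\to V_S^*$ satisfying

$$\mathcal E(X)\,X=0\qquad\text{for all }X\in\mathfrak k_S. \tag{7}$$

Thus energies add when generators add, and each flow conserves its own energy.

**Theorem 2.** *In the setting of Theorem 1, every energy assignment determines one real number $\hbar_s$ for each sector, such that for all $\Omega\in\mathrm{Herm}(H_s)$ and all states $\omega$,*

$$\mathcal E\big(-\mathrm i[\Omega,\cdot\,]\big)(\omega)=\hbar_s\,\mathrm{tr}(\Omega\rho_s)+c(\Omega), \tag{8}$$

*where $c(\Omega)$ does not depend on $\omega$.*

*Proof.* Polarising (7) gives

$$\mathcal E(X)X'=-\mathcal E(X')X. \tag{9}$$

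If $X$ and $X'$ commute, then $\mathcal E(X')X^2=-\mathcal E(X)XX'=0$. Since $X$ generates a bounded group, it is diagonalisable. Hence $\mathcal E(X')X=0$, and by (9) also $\mathcal E(X)X'=0$.

Let $X=-\mathrm i[\Omega,\cdot\,]$ act on sector $s$. It commutes with the generators on every other sector and on every $W_i$. On each of those factors, only multiples of the unit are conserved by all its generators, since otherwise $S$ would not be ergodic. Therefore

$$\mathcal E(X)(\omega)=\mathrm{tr}\big(\hat H(\Omega)\rho_s\big),$$

where $\hat H(\Omega)$ is Hermitian and linear in $\Omega$. By the first paragraph, $\hat H(\Omega)$ commutes with every Hermitian operator that commutes with $\Omega$.

For a rank-one projection $P$, this means $\hat H(P)=\hbar(P)P+c(P)1$. Equation (9), applied to two such projections, gives

$$\big(\hbar(P)-\hbar(Q)\big)[P,Q]=0 .$$

For any two rank-one projections there is a third that commutes with neither. So $\hbar(P)$ is constant. These projections span $\mathrm{Herm}(H_s)$, and (8) follows. ∎

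The last step is a matrix case of the theory of commuting maps [21].

By (4), the matrix element of $\rho_s$ between eigenvectors $a,b$ of $\Omega$ oscillates with frequency $\nu_{ab}=(\Omega_a-\Omega_b)/2\pi$. By (8), the corresponding energies obey

$$\varepsilon_a-\varepsilon_b=h_s\nu_{ab},\qquad h_s=2\pi\hbar_s. \tag{10}$$

If a pure state of the sector recurs after a time $\tau$, then $(\varepsilon_a-\varepsilon_b)\tau$ is an integer multiple of $h_s$ for any two occupied levels. This is the quantisation of action.

Equation (10) applies in particular when $\Omega$ acts on a single $H_{is}$. The constant measured on one part therefore equals the constant measured on every other part in the same sector. Its sign is a convention, reversed by transposing the sector, and the value zero corresponds to a trivial assignment.

## 3. Consequences and solutions of particular problems

**(1)** *A characterisation of quantum theory by one dynamical condition.* Call a subspace of observables *autonomous* if it contains $u_S$ and is invariant under all flows. Its expectation values then obey closed equations of motion.

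**Corollary 1.** *Let $S=A_1\cdots A_m$, with $m\ge2$ and all $\dim V_{A_i}\ge2$. The following are equivalent.*

*(i) The only autonomous subspaces are $\mathbb Ru_S$ and $V_S^*$.*

*(ii) The states of each $A_i$ are the density matrices on a complex Hilbert space, those of $S$ are the density matrices on the tensor product, and the flows of $S$ are all the unitary evolutions.*

*Proof.* Assume (i). A nonconstant conserved observable would span, with $u_S$, a two-dimensional autonomous subspace, whereas $\dim V_S\ge4$. So $S$ is ergodic.

By (4), the observables of any one sector, or of any one $W_i$, are autonomous. Hence exactly one of these factors has dimension greater than one. It cannot be a $W_i$, since at least two parts are nontrivial. Theorem 1 now gives (ii), because the states of $A_i$ are the marginals of those of $S$.

Conversely, unitary conjugation acts irreducibly on traceless Hermitian matrices. ∎

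In this case Theorem 2 gives a single Planck constant for all parts.

**(2)** *Local tomography with continuous reversibility.* The postulate of *continuous reversibility* [6] says that any pure state can be carried to any other by a continuous reversible evolution. It implies that $K_S$ is transitive on pure states. A conserved observable is then constant on pure states, so $S$ is ergodic. We need the postulate only for the composite.

**Corollary 2.** *If $K_S$ is transitive on the pure states of $S=A_1\cdots A_m$, then in the coordinates (3) every pure state has the form*

$$\omega=\bigotimes_s|\psi_s\rangle\langle\psi_s|\ \otimes\ \bigotimes_i\sigma_i,\qquad \psi_s\in H_s,\quad\sigma_i\in W_i,\quad w_i(\sigma_i)=1. \tag{11}$$

*All choices of unit vectors $\psi_s$ occur.*

*Proof.* Fix $i$. Choose a rank-one projection $P_s$ on each $H_{is}$, and put $Q_s=1-P_s$. By Theorem 1(b), the observables $u_{A_i}Q_s\bar Q_s$ are nonnegative on $C_{A_i}$. Their common zeros form a face $F$. This face is nonzero, since it contains the image of $C_{A_i}$ under $\prod_sP_s\bar P_s$.

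For $\alpha\in F$ we have $Q_s\bar Q_s\alpha=0$. Applying Theorem 1(b) to $P_s+cQ_s$ gives

$$P_s\bar P_s\alpha+c\,Q_s\bar P_s\alpha+\bar c\,P_s\bar Q_s\alpha\in C_{A_i}\qquad\text{for all }c\in\mathbb C .$$

The cone contains no line, so the last two terms vanish. Thus $\alpha=\bigotimes_sP_s\otimes\sigma_i$ for some $\sigma_i$. Every nonzero face contains a pure state, so $A_i$ has a pure state of this form.

A product of pure states is pure. Indeed, suppose $\alpha\otimes\beta=\omega'+\omega''$ with both terms in the cone. By (P3) and purity of $\alpha$, $(1\otimes f)\omega'\in\mathbb R\alpha$ for every outcome $f$. So $\omega'\in\alpha\otimes V_B$, and likewise $\omega'\in V_A\otimes\beta$.

Hence $S$ has one pure state of the form (11). By (4), $K_S$ preserves this form and contains all unitaries of each sector. Transitivity completes the proof. ∎

The composite thus consists of ordinary quantum systems and inert factors. These never interact with one another and are at most classically correlated. Item (5) shows that the conclusion cannot be strengthened.

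**(3)** *Bell correlations.* The inert factors can have nonquantum state spaces, and a local measurement can address several sectors at once. Neither possibility produces new correlations. This proves, at the level of Bell correlations and for continuous reversibility, the conjecture of Al-Safi and Short [8] that locally tomographic reversible theories can be represented within quantum theory.

**Corollary 3.** *Under the hypothesis of Corollary 2, every correlation obtained by local measurements on $A_1,\dots,A_m$ has a finite-dimensional quantum realisation. In particular, Tsirelson's bound holds.*

*Proof.* Every state is a finite mixture of pure states, and quantum correlations form a convex set. So it suffices to treat (11). For an outcome $f$ of $A=A_i$, define a Hermitian operator $F$ on $\bigotimes_sH_{is}$ by

$$\mathrm{tr}(F\rho)=f(\rho\otimes\sigma_i).$$

The operators belonging to one measurement sum to the identity. The joint probabilities are the expectation values of their tensor products in $\bigotimes_s\psi_s$. It remains to show that $F\ge0$.

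Let $A'$ be another copy of $A$. If $\dim H_{is}>1$, choose $j\ne i$ with $\dim H_{js}>1$. The algebra $\mathfrak g_{A'S}$ contains both $M_{is}\otimes M_{js}$ and $M'_{is}\otimes M_{js}$, where the prime denotes action on $A'$. Their commutators include

$$x\otimes x'\otimes[y,y'],\qquad x\in M_{is},\quad x'\in M'_{is},\quad y,y'\in M_{js}.$$

By Lemma 1, $M_{is}\otimes M'_{is}\subset\mathfrak g_{AA'}$. By Lemma 6, all maps $\rho\mapsto k\rho k^\dagger$ on $H_{is}\otimes H'_{is}$ are admissible.

The marginal of (11) on $A$ is a product of density matrices, one for each $s$, with $\sigma_i$. Take two copies of it and apply suitable rank-one maps $k$. This shows that $\bigotimes_s\Phi_s\otimes\sigma_i\otimes\sigma_i$ is a state of $AA'$, where $\Phi_s$ is the standard maximally entangled state. Conditioning on $f$ gives $F^{\mathsf T}\otimes\sigma_i\in C_{A'}$.

Every state of $A$ is a marginal of a state of $S$. By (11), applying $w_i$ to it gives a positive matrix. The same holds for the copy $A'$. Therefore $F^{\mathsf T}\ge0$, and so $F\ge0$. ∎

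**(4)** *An arbitrary partner of a quantum system.* We now drop ergodicity. Let $A$ be an ordinary quantum system of dimension $n\ge2$: its states are the density matrices, and all maps $\rho\mapsto k\rho k^\dagger$ are admissible. Let $B$ be any system satisfying the assumptions of section 2.1, for example a finite-dimensional model of a gravitational degree of freedom. The theorem of [13] excludes a classical $B$ with back-reaction. For continuous evolutions we can determine what replaces it.

**Theorem 3.** *There are a finite-dimensional C\*-algebra $\mathcal N$ and an affine map $\omega\mapsto\varphi_\omega$ from the states of $AB$ onto the states of $M_n(\mathbb C)\otimes\mathcal N$ with the following properties. The map preserves the marginal on $A$ and takes product states to product states. For each $X\in\mathfrak k_{AB}$ there is a self-adjoint $\Omega\in M_n(\mathbb C)\otimes\mathcal N$ such that*

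$$\varphi_{e^{tX}\omega}(z)=\varphi_\omega\big(e^{\mathrm i\Omega t}ze^{-\mathrm i\Omega t}\big). \tag{12}$$

*Proof.* The linear automorphisms of the cone of positive matrices are congruences, possibly composed with transposition [22]. So $\mathfrak g_A=\mathbb C1\oplus\mathfrak s\oplus\bar{\mathfrak s}$, where $M=\mathbb C1\oplus\mathfrak s$ is the algebra of left multiplications. Lemmas 1 and 3 and the isotypic decomposition give

$$\mathfrak g_{AB}=(1\otimes\mathfrak g_B)\oplus(\mathfrak s\otimes N)\oplus(\bar{\mathfrak s}\otimes\bar N), \tag{13}$$

where $N$ is a unital associative algebra and a Lie ideal of $\mathfrak g_B$.

For $0\ne a\in\mathfrak s$ and $x,y\in N$, we have $[a\otimes x,\bar a\otimes\bar y]=a\bar a\otimes[x,\bar y]$. Since $a\bar a\notin\mathfrak g_A$, Lemma 1 forces $[x,\bar y]=0$. Lemma 6 therefore applies to $N$ and to $M\otimes N$.

*The involution.* Let $x\in N$, and suppose $u_B(x\bar x\beta)=0$ for an interior state $\beta$. The cone-preserving map $x\bar x$ then annihilates an interior point, so it is zero. By Lemma 6, $1+cx+\bar c\bar x$ preserves the cone for all $c\in\mathbb C$. As the cone contains no line, $x=0$. Thus

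$$u_B(x\bar x\beta)>0\qquad\text{for }0\ne x\in N. \tag{14}$$

In particular, $x\mapsto u_Bx$ is injective on $N$.

Let $\mathcal N$ consist of those $x\in N$ for which some $x^*\in N$ satisfies $u_Bx^*=u_B\bar x$. The element $x^*$ is unique and antilinear in $x$. Conjugating its defining equation gives $x^{**}=x$. For $x,y\in\mathcal N$,

$$u_By^*x^*=u_B\bar yx^*=u_Bx^*\bar y=u_B\bar x\bar y .$$

So $\mathcal N$ is a unital \*-algebra. By (14), $u_B(x^*y\beta)$ is an inner product on $\mathcal N$. Left multiplication is a faithful \*-representation for this inner product, so $\mathcal N$ is a C\*-algebra.

*The states.* Write $u=u_{AB}$. On $M\otimes\mathcal N$ we have $uz^*=u\bar z$. Define $\varphi_\omega(z)=u(z\omega)$. Then $\varphi_\omega(z^*z)=u(\bar zz\omega)\ge0$, so $\varphi_\omega$ is a state. The claims about marginals and products are immediate.

For a product $\omega$ of interior states, $\varphi_\omega$ is faithful. Also $\varphi_{z\bar z\omega}(y)=\varphi_\omega(z^*yz)$. Every positive functional on a finite-dimensional C\*-algebra arises in this way from a faithful one. So the map is onto.

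*The dynamics.* Let $\tau_j$ be a basis of the traceless Hermitian matrices. By (13),

$$X=-\mathrm i(\Omega'-\bar\Omega')+1\otimes b,\qquad\Omega'=\sum_j\tau_j\otimes h_j,\quad h_j\in N,\quad b\in\mathfrak L_B. \tag{15}$$

The observables $\mathrm{tr}$ and $\mathrm{tr}(\tau_j\,\cdot)$ are linearly independent. So $uX=0$ means that $u_Bb=0$ and $u_Bh_j=u_B\bar h_j$. Thus each $h_j$ is a self-adjoint element of $\mathcal N$.

For $x\in\mathcal N$, the commutator $[x,b]$ lies in $N$, and

$$u_B[x^*,b]=u_B\bar xb=u_B\overline{[x,b]} .$$

Hence $x\mapsto[x,b]$ is a \*-derivation of $\mathcal N$. In finite dimension it is inner: $[x,b]=\mathrm i[h_0,x]$ for a self-adjoint $h_0\in\mathcal N$.

Put $\Omega=\Omega'+1\otimes h_0$. For $z\in M\otimes\mathcal N$ we have $uz\bar\Omega'=u\bar\Omega'z=u\Omega'z$ and $uzb=u[z,b]$. Therefore $uzX=\mathrm i\,u[\Omega,z]$, which integrates to (12). ∎

So $B$ affects $A$ only through a density matrix on $\mathcal N$ and an ordinary Hamiltonian. If $B$ is classical, $\mathfrak L_B$ consists of diagonal matrices, and $u_Bh_j=u_B\bar h_j$ gives $h_j=\bar h_j$. By (15), the marginal of $B$ then evolves under $b$ alone. This recovers, for finite classical systems and continuous evolutions, the absence of back-reaction found in [13].

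**(5)** *Sharpness of the statements.* Three examples show the role of the qualifications.

*Several sectors and inert factors can occur.* Fix $r$. Let a system be a list of $r$ Hilbert spaces together with finitely many convex bodies, each having a connected symmetry group transitive on its extreme points. Compose systems by tensoring the Hilbert spaces sector by sector and joining the lists of bodies. Take as states the mixtures of products of one density matrix per sector and one point per body. Take products of outcomes on these factors as measurement outcomes.

This theory satisfies (P1)–(P3) and continuous reversibility. With traceless $\Omega_s$, the energy $\sum_s\hbar_s\mathrm{tr}(\Omega_s\rho_s)$ satisfies (7) for arbitrary constants $\hbar_s$. So universality is forced exactly as far as interaction extends. Purification fails in this theory whenever an inert body or two nontrivial sectors are present, so it lies outside the scope of [15].

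*Ergodicity is needed in Theorem 1.* In a theory with only separable states, a classical bit can control the speed of rotation of a disc. This is a nonlocal flow, although the spaces $V$ have dimensions 2 and 3 and so contain no factor $\mathrm{Herm}(H)$ with $\dim H>1$. The value of the bit is conserved by every flow.

*Local tomography is needed.* Quantum theory over the real numbers has continuous reversibility and interaction, but violates (P1).

## 4. Conclusion: What interaction explains

Under (P1)–(P3), and in the absence of superselection, every continuous reversible interaction is a complex quantum interaction. The Hilbert spaces, their tensor product, the density matrices and the Schrödinger equation all follow. An additive conserved energy then obeys Planck's relation, with a common constant throughout each sector. This gives a precise and provable form to the thesis of [2], and extends the interaction theorems of [10–12] from qubits and balls to arbitrary state spaces.

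The results have definite limits. They concern finite-dimensional systems and continuous evolutions, so the discrete form of the conjectures in [8,9] is not settled. They use the freedom to add spectator systems. This is standard for a physical theory, but it is not assumed in [11,12] or in a formulation of the problem for one fixed pair of systems, and those statements are not formally contained in ours. Theorem 2 requires energy to be defined for all flows. We do not show that every quantum channel can be implemented, as [15,16] do from their postulates. The numerical value of h, which converts units of frequency into units of energy, is not determined.
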